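\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rKO}{\widetilde{KO}{}^0}

\title{Exotic spheres at bounded Lipschitz distance from the standard
sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is a constant $L$, independent of the dimension,
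such that every homotopy sphere of dimension at least five which
bounds a parallelizable manifold has a smooth metric that is
$L$-bi-Lipschitz to the round sphere. Thus Shikata's distance between
differentiable structures is bounded on the groups $bP_{n+1}$,
although their orders are not. We also prove that the smoothings
induced from a fixed finite complex have uniformly bounded distortion
on all manifolds of dimension at least five. It follows that Shikata's
distance is bounded on a family of Hitchin spheres, one in each
dimension $8j+1$ and $8j+2$, and on the $\beta$-family at each prime
$p\geq5$. We do not decide whether it is bounded on all homotopy
spheres.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $M$ and $M'$ be closed smooth manifolds of dimension $n$. We denote
by
\begin{equation*}
    \lambda(M,M')\in[1,+\infty]
\end{equation*}
the infimum of the numbers $L$ for which there are smooth Riemannian
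metrics on $M$ and $M'$ and an $L$-bi-Lipschitz homeomorphism
$M\to M'$. Up to normalization, $\log\lambda$ is the {\em distance
between differentiable structures} introduced by Y. Shikata \cite{Sh}.

Since the metrics are free, $\lambda$ depends only on the two smooth
structures, and it is able to tell them apart. Shikata proved that $M$
and $M'$ are diffeomorphic if $\lambda(M,M')<1+\varepsilon(n)$, and
H.~Karcher showed that $\varepsilon(n)$ can be taken of the order of
$n^{-2}$ \cite{Ka}. See \cite{KT} for related sphere theorems. On the
other hand, by a theorem of D. Sullivan \cite{Su}, $\lambda(M,M')$ is
finite if $M$ and $M'$ are homeomorphic and $n\neq4$. An exotic sphere
$\Sigma$ of dimension $n\geq5$ therefore has an invariant
$1<\lambda(\Sigma,S^n)<+\infty$.

These results estimate $\lambda(\Sigma,S^n)$ from below. The opposite
problem is to know how large it can be, and first of all whether it
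stays bounded when $n$ tends to infinity. The usual homeomorphism
$S^n\to\Sigma$ is the cone on a diffeomorphism of $S^{n-1}$ given by
the $h$-cobordism theorem, and this theorem says nothing about
derivatives. There are quantitative results in smoothing theory.
F.~Manin and S.~Weinberger \cite[Appendix A]{MW} control the smoothings
of a triangulated manifold in terms of its dimension and of the local
complexity of the triangulation, and S.~Cattalani \cite{Ca} treats
polyhedral manifolds of dimension at most four. We know of no earlier
upper bound that is uniform in the dimension.

In this paper we solve the problem for the group $bP_{n+1}$ of homotopy
spheres which bound parallelizable manifolds. We find an absolute
constant $L$ such that
\begin{equation*}
    \lambda(\Sigma,S^n)\leq L\qquad
    \text{for all } n\geq5 \text{ and all } \Sigma\in bP_{n+1},
\end{equation*}
and the metric on $S^n$ can be taken to be the round one
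(Theorem \ref{thm.bP}). This covers the spheres of Milnor and Kervaire
and all their multiples. Recall that the order of $bP_{4k}$ grows faster
than exponentially in $k$ \cite{KM}.

We also go beyond $bP_{n+1}$. To any map $y$ from a finite complex $Y$
to the space $\PL/O$ which classifies smoothings, we associate a
constant $L(y)$. It bounds the distortion of every smoothing induced
from $y$, on every closed manifold of dimension at least five
(Theorem \ref{thm.finite}). We deduce uniform bounds for homotopy
spheres with nonzero $\alpha$-invariant, which have no metric of
positive scalar curvature \cite{Hi}, and for the spheres of the
$\beta$-family at a fixed prime (Theorem \ref{thm.periodic}).

The proofs have three ingredients.\smallskip

\noindent $\bullet$ Firstly, the existence of metrics making a given map
$L$-bi-Lipschitz is a convex condition. It can therefore be checked in
each tangent space separately.

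\noindent $\bullet$ Secondly, a map $M\to Y$ embeds $M$ in the product
of $M$ with an open neighborhood of $Y$ in some $\RR^d$. On this product
the induced smoothing has the same distortion as on the second factor.
We remove the $d$ normal directions one at a time, with an arbitrarily
small loss. This is a controlled form of the Cairns--Hirsch product
theorem \cite{HM}, and it uses transverse fields in the sense of
J.~H.~C.~Whitehead \cite{Wh}.

\noindent $\bullet$ Finally, the Brieskorn spheres carry actions of
$\Sp(m)$ for which any two points can be moved into a submanifold of
bounded dimension. One equivariant homeomorphism in that dimension then
gives homeomorphisms in all higher dimensions with the same constant.
Such actions, and their periodicity in $m$, are classical: see
\cite{DH} for the smooth theory and \cite{CWY} for the topological one.
\smallskip

Our answer to the general problem is incomplete. We do not know whether
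$\lambda(\Sigma,S^n)$ is bounded on {\em all} homotopy spheres, and our
constants are not explicit.

Section \ref{sec.distortion} defines the distortion of a piecewise
smooth map, and Section \ref{sec.smoothings} recalls the facts of
smoothing theory that we use. The slicing construction is carried out in
Section \ref{sec.slicing} and the equivariant one in Section
\ref{sec.brieskorn}. The last section contains the bounds for homotopy
spheres and a discussion of their scope.

\section{Piecewise smooth maps and their distortion\label{sec.distortion}}

Manifolds have no boundary unless we say otherwise. An {\em open
embedding} is a continuous injective map between manifolds of the same
dimension. It is open by invariance of domain.

\subsection{Piecewise smooth embeddings}

\begin{definition}\label{def.ps}
A {\em piecewise smooth embedding} is an open embedding $e:W\to W'$ of
smooth manifolds, together with:
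\begin{enumerate}[\rm (i)]
\item a locally finite cover of $W$ by closed sets $C_i$,
\item local diffeomorphisms $e_i$ from open neighborhoods of the $C_i$
to $W'$, such that $e=e_i$ on $C_i$.
\end{enumerate}
For $p\in W$ we let $\cA(e,p)=\{d_pe_i\ \vert\ p\in C_i\}$. This is a
finite set of isomorphisms $T_pW\to T_{e(p)}W'$. The {\em distortion} of
$e$ at $p$ is
\begin{equation*}
    K(e,p):=\inf\ \max_{A\in\cA(e,p)}\max\big(\|A\|,\|A^{-1}\|\big),
\end{equation*}
where the infimum is over all inner products on $T_pW$ and
$T_{e(p)}W'$. The {\em regular subspace} at $p$ is
\begin{equation*}
    R(e,p):=\{\xi\in T_pW\ \vert\ A\xi=B\xi
    \text{ for all } A,B\in\cA(e,p)\}.
\end{equation*}
\end{definition}

A point close to $p$ lies only in sets $C_i$ which contain $p$. This has
two consequences. A strict inequality satisfied by the elements of
$\cA(e,p)$ remains true at nearby points. Moreover, near $p$ the map $e$
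is a continuous selection of finitely many diffeomorphisms which agree at
$p$, and near $e(p)$ the map $e^{-1}$ is a continuous selection of their
inverses.

\begin{example}\label{ex.pd}
Let $N\subset\RR^d$ be open, with a locally finite linear triangulation.
Let $h:N\to N'$ be a homeomorphism onto a smooth manifold which is a
smooth embedding on each closed simplex. Then $h$ is piecewise smooth,
the $C_i$ being the $d$-simplices. Its distortion is bounded on compact
sets. If $z$ lies in the open simplex $\sigma$, then
$T_z\sigma\subset R(h,z)$.
\end{example}

\subsection{Adapted metrics}

\begin{proposition}\label{prop.metrics}
Let $e:W\to W'$ be a piecewise smooth embedding, $Z\subset W$ a compact
set, and suppose that $K(e,p)<K$ for all $p\in Z$. Then there are smooth
Riemannian metrics $g$ on $W$ and $g'$ on $W'$ such that
\begin{equation}\label{eq.adapted}
    K^{-2}g<A^*g'<K^2g\qquad\text{for all } p\in Z,\ A\in\cA(e,p).
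\end{equation}
If $Z=W$ and $e$ is onto, then $e$ is $K$-bi-Lipschitz for these
metrics.
\end{proposition}

\begin{proof}
For each $p\in Z$ there are metrics which satisfy the inequalities
\eqref{eq.adapted} at $p$, and hence near $p$. So we can cover $Z$ by
finitely many open sets $O_j$ on which they hold for metrics $g_j$,
$g_j'$. Choose continuous functions $\rho_j\geq0$ with compact support
in $O_j$ and with $\sum\rho_j>0$ on $Z$. The forms
\begin{equation*}
    g=\sum\rho_j\,g_j,\qquad g'=\sum(\rho_j\circ e^{-1})\,g'_j
\end{equation*}
are continuous metrics near $Z$ and $e(Z)$, and they satisfy
\eqref{eq.adapted}. The pairs $(p,A)$ with $p\in Z$ form a compact set.
Thus \eqref{eq.adapted} is preserved when we approximate $g$ and $g'$
there by smooth metrics on $W$ and $W'$.

Suppose that $Z=W$, and let $\gamma$ be a smooth curve in $W$. Near a
time $t$, the curve $e\circ\gamma$ is a selection of finitely many smooth
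curves whose speed at $t$ is at most $K|\gamma'(t)|$. Hence its length is
at most $K$ times that of $\gamma$. The same argument applies to
$e^{-1}$.
\end{proof}

\section{Smoothings and their classifying maps\label{sec.smoothings}}

The results of this section are classical. Our references are
\cite{KS,HM,KM,MM}.

\subsection{The class of an open embedding}
An open embedding $e:W\to W'$ of smooth manifolds induces an isomorphism
between the topological microbundles underlying $TW$ and $e^*TW'$. After
stabilization this defines a class $c(e)\in[W,\TOP/O]$. The following
properties are immediate from the definition.
\begin{enumerate}[\rm (C1)]
\item If $a$ and $b$ are smooth open embeddings, then
$c(a\circ e\circ b)=b^*c(e)$.
\item If $P$ is a smooth manifold, then $c(\id_P\times e)$ is the pull
back of $c(e)$ to $P\times W$.
\item The class $c(e)$ is constant in a continuous family of open
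embeddings.
\end{enumerate}
We use the same letter for a map to $\PL/O$ and for its composite with
$\PL/O\to\TOP/O$. We shall need two theorems.

\begin{theorem}\label{thm.KS} \cite[Essays I and IV]{KS}
Let $f_0:M\to M_0$ and $f_1:M\to M_1$ be homeomorphisms of closed smooth
manifolds of dimension at least five. If $c(f_0)=c(f_1)$, then
$f_1\circ f_0^{-1}$ is isotopic to a diffeomorphism.
\end{theorem}

\begin{theorem}\label{thm.HM} \cite{HM}
Let $N\subset\RR^d$ be open and let $y:N\to\PL/O$ be a map. There is a
homeomorphism $h:N\to N'$ as in Example \ref{ex.pd} with $c(h)=y$.
\end{theorem}

\subsection{Homotopy spheres\label{sec.spheres}}
Let $\Theta_n$ be the group of oriented homotopy $n$-spheres, $n\geq5$.
The class of an orientation preserving homeomorphism $S^n\to\Sigma$ gives
isomorphisms
\begin{equation*}
    \Theta_n\simeq\pi_n(\PL/O)\simeq\pi_n(\TOP/O).
\end{equation*}
The space $\PL/O$ is a simply connected $H$-space with finite homotopy
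groups. The map $\Theta_n\to\pi_n(G/O)$ sends $\Sigma$ to the image of its
framed bordism class under $\pi_n^s=\pi_n(G)\to\pi_n(G/O)$. Its kernel is
the finite cyclic group $bP_{n+1}$, which is zero for $n$ even and for
$n=5$.

For $n$ odd, $n\geq7$, let $B^n$ be the intersection of the unit sphere of
$\CC^{(n+3)/2}$ with the zero set of
\begin{equation}\label{eq.brieskorn}
\begin{array}{ll}
    z_1^5+z_2^3+z_3^2+\dots+z_{(n+3)/2}^2 & \text{ if } n\equiv3\bmod4,\\[2pt]
    z_1^3+z_2^2+z_3^2+\dots+z_{(n+3)/2}^2 & \text{ if } n\equiv1\bmod4.
\end{array}
\end{equation}
By a theorem of Brieskorn \cite{Br}, $B^n$ is a homotopy sphere which
generates $bP_{n+1}$.

A map $y$ from a finite complex $Y$ to $G/O$ is a stable vector bundle
with a fibre homotopy trivialization. Such a bundle has a canonical spin
structure. It thus has two Thom classes in real $K$-theory, one from the
spin structure and one from the trivialization. Their quotient is a unit
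$1+\kappa(y)$, where $\kappa(y)\in\rKO(Y)$ is natural in $Y$
\cite[Chapter 5]{MM}. On the image of $\pi_n^s$, the invariant $\kappa$ is
the $KO$-degree, that is, the $\alpha$-invariant of a framed manifold.
Hence, for $n\equiv1,2\bmod8$,
\begin{equation}\label{eq.alpha}
    \kappa(\Sigma)=\alpha(\Sigma)\in\rKO(S^n)=\ZZ/2 .
\end{equation}

\section{The slicing construction\label{sec.slicing}}

\subsection{Removing one variable}
Let $M$ be a closed smooth manifold. We identify it with
$M\times\{0\}\subset M\times\RR^d$.

\begin{definition}
A {\em $K$-thickening of $M$ of codimension $d$} is a piecewise smooth
embedding $e:W\to W'$, where $W$ is an open neighborhood of $M$ in
$M\times\RR^d$, such that for all $p\in M$:
\begin{enumerate}[\rm (i)]
\item $K(e,p)<K$,
\item the projection $R(e,p)\to\RR^d$ is onto.
\end{enumerate}
Its {\em class} is $c(e)\vert_M\in[M,\TOP/O]$.
\end{definition}

\begin{proposition}\label{prop.slice}
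If $M$ has a $K$-thickening of codimension $d\geq1$, then it has a
$K$-thickening of codimension $d-1$ with the same class.
\end{proposition}

\begin{proof}
Let $e:W\to W'$ be the given thickening and let $t$ be the last coordinate
of $\RR^d$. By Proposition \ref{prop.metrics} and compactness, there are
metrics and a number $K_0<K$ such that $\|A\|,\|A^{-1}\|\leq K_0$ for all
$p\in M$ and $A\in\cA(e,p)$. Fix $\varepsilon>0$ with
$(1+\varepsilon)K_0<K$.

\smallskip\noindent {\em A transverse field.} Call a vector
$X\in T_{e(p)}W'$ admissible if
\begin{equation}\label{eq.admissible}
    |dt|\cdot|A^{-1}X-B^{-1}X|<\varepsilon\,dt(A^{-1}X)
    \qquad\text{for all } A,B\in\cA(e,p).
\end{equation}
In particular $dt(A^{-1}X)>0$. The admissible vectors at $e(p)$ form a
convex cone. If $p\in M$ this cone is not empty, since it contains $A\xi$
for any $\xi\in R(e,p)$ with $dt(\xi)>0$. A vector field which is
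admissible at one point is admissible at nearby points. A partition of
unity on $W'$ therefore gives a smooth, compactly supported vector field
$X$ which is admissible on $e(W_1)$, for some open neighborhood $W_1$ of
$M$. Let $\Phi_s$ be its flow.

The function $\tau=t\circ e^{-1}$ is locally a continuous selection of
finitely many smooth functions, whose derivatives along $X$ are the
positive numbers $dt(A^{-1}X)$. So $\tau$ is strictly increasing along
the trajectories of $X$ in $e(W_1)$.

\smallskip\noindent {\em The slice.} Let $V$ be a relatively compact open
neighborhood of $M$ in $W_1\cap\{t=0\}$. Choose $r>0$ such that
$\Phi_s(e(V))\subset e(W_1)$ for $|s|\leq2r$. Since $\tau$ vanishes on
$e(V)$, the map
\begin{equation*}
    V\times\,]-r,r[\ \longrightarrow W',\qquad
    (v,s)\longmapsto\Phi_s(e(v))
\end{equation*}
is injective. It is thus a homeomorphism onto an open set $U$. Let $V'$ be
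the space of trajectories of $X$ in $U$, and $q:U\to V'$ the projection.
Small smooth hypersurfaces transverse to $X$ give charts of $V'$, and the
changes of charts are smooth because they are given by the flow. In this
way $V'$ is a smooth manifold and $q$ is a submersion with
$\ker dq=\RR X$. The map
\begin{equation*}
    f:=q\circ e\vert_V:V\longrightarrow V'
\end{equation*}
is a homeomorphism.

We equip $f$ with the closed sets $C_i\cap V$ and the restrictions of the
maps $q\circ e_i$ to small neighborhoods of these sets in $V$. These are
local diffeomorphisms, because $A^{-1}X\notin\ker dt$. Thus $f$ is
piecewise smooth and
\begin{equation*}
    \cA(f,p)=\{\,dq\circ A\vert_{\ker dt}\ \vert\ A\in\cA(e,p)\}.
\end{equation*}
In particular $R(f,p)$ contains $R(e,p)\cap\ker dt$, which projects onto
$\RR^{d-1}$ when $p\in M$.

\smallskip\noindent {\em The distortion.} Let $p\in M$. We give
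$T_{f(p)}V'=T_{e(p)}W'/\RR X$ the quotient inner product. Each
$A\in\cA(e,p)$ defines a Euclidean norm on $T_pV=\ker dt$ by
\begin{equation*}
    \|\xi\|_A:=\min_{a\in\RR}|\xi-aA^{-1}X| ,
\end{equation*}
and we have $K_0^{-1}\|\xi\|_A\leq|dq(A\xi)|\leq K_0\|\xi\|_A$. Let $a$
realize the minimum. Applying $dt$ to $\xi-aA^{-1}X$ gives
$|a|\,dt(A^{-1}X)\leq|dt|\,\|\xi\|_A$. By \eqref{eq.admissible}, it
follows that
\begin{equation*}
    \|\xi\|_B\leq\|\xi\|_A+|a|\,|A^{-1}X-B^{-1}X|
    \leq(1+\varepsilon)\|\xi\|_A
\end{equation*}
for all $A,B\in\cA(e,p)$. Using any one of these norms on $T_pV$, we
obtain $K(f,p)\leq(1+\varepsilon)K_0<K$.

\smallskip\noindent {\em The class.} Patching the flow times from local
transversals with a partition of unity on $V'$, we get a smooth function
$\sigma:U\to\RR$ with $X\sigma=1$. Both $\sigma$ and $\tau$ are strictly
increasing on the fibres of $q$. Hence the maps
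\begin{equation*}
    \Theta_u=\big(q,(1-u)\sigma+u\tau\big):U\longrightarrow V'\times\RR,
    \qquad u\in[0,1],
\end{equation*}
are open embeddings, and $\Theta_0$ is a smooth one. By (C1) and (C3),
$c(e)=c(\Theta_1\circ e)$ on $e^{-1}(U)$. Now
$\Theta_1\circ e(v,t)=(q\circ e(v,t),t)$. On a small neighborhood
$V_0\times\,]-\delta,\delta[$ of $M$, the maps
\begin{equation*}
    (v,t)\longmapsto\big(q\circ e(v,ut),t\big),\qquad u\in[0,1],
\end{equation*}
are open embeddings, and they join $f\times\id$ to $\Theta_1\circ e$. By
(C2) and (C3), we conclude that $c(f)\vert_M=c(e)\vert_M$.
\end{proof}

\subsection{Smoothings induced from a finite complex}

\begin{theorem}\label{thm.finite}
Let $Y$ be a finite complex and $y:Y\to\PL/O$ a map. There is a constant
$L(y)$ with the following property. Let $f:M\to M'$ be a homeomorphism of
closed smooth manifolds of any dimension $n\geq5$, and suppose that
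$c(f)=y\circ g$ for some map $g:M\to Y$. Then $f$ is isotopic to a
homeomorphism which is $L(y)$-bi-Lipschitz for suitable smooth Riemannian
metrics on $M$ and $M'$.
\end{theorem}

\begin{proof}
We may assume that $Y$ is a compact polyhedron in $\RR^d$. Let $N$ be the
interior of a regular neighborhood of $Y$, and extend $y$ to $N$ by the
retraction. Theorem \ref{thm.HM} gives a piecewise smooth homeomorphism
$h:N\to N'$ with $c(h)=y$. Fix a compact neighborhood $N_0$ of $Y$ in $N$
and a number $L(y)$ such that $K(h,z)<L(y)$ for all $z\in N_0$. These
choices depend only on $y$.

After a homotopy in $N$, the map $g$ is smooth, takes its values in the
interior of $N_0$, and is transverse to all open simplices. For $w$ in a
small ball of $\RR^d$ we set
\begin{equation*}
    \Psi(x,w)=(x,g(x)+w)\in M\times N,\qquad
    e=(\id_M\times h)\circ\Psi .
\end{equation*}
The map $\Psi$ is a smooth open embedding, so $e$ is piecewise smooth and
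\begin{equation*}
    \cA(e,(x,0))=\{(\id\oplus A)\circ d\Psi\ \vert\ A\in\cA(h,g(x))\}.
\end{equation*}
Thus $K(e,(x,0))\leq K(h,g(x))<L(y)$. If $g(x)$ lies in the open simplex
$\sigma$, then $R(e,(x,0))$ contains
\begin{equation*}
    \{(\xi,\omega)\in T_xM\oplus\RR^d\ \vert\
    dg(\xi)+\omega\in T_{g(x)}\sigma\},
\end{equation*}
which projects onto $\RR^d$ by transversality. So $e$ is an
$L(y)$-thickening of $M$. By (C1) and (C2), its class is $y\circ g$.

Applying Proposition \ref{prop.slice} $d$ times, we obtain a piecewise
smooth homeomorphism $f_0:M\to M_0$ with $c(f_0)=c(f)$ and with distortion
less than $L(y)$ at every point. By Proposition \ref{prop.metrics}, it is
$L(y)$-bi-Lipschitz for suitable metrics. By Theorem \ref{thm.KS}, $f$ is
isotopic to $\varphi\circ f_0$ for a diffeomorphism $\varphi:M_0\to M'$.
It remains to transport the metric of $M_0$ by $\varphi$.
\end{proof}

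\begin{corollary}\label{cor.dimension}
For each $n\geq5$ there is a constant $L_n$ such that
$\lambda(M,M')\leq L_n$ for any two PL homeomorphic closed smooth
$n$-manifolds.
\end{corollary}

\begin{proof}
The space $\PL/O$ has a CW model with finite skeleta. The class of a PL
homeomorphism lifts to $\PL/O$, hence to its $n$-skeleton. We take this
skeleton for $Y$.
\end{proof}

\section{Brieskorn spheres and symplectic groups\label{sec.brieskorn}}

\subsection{The actions}
Fix $s\in\{7,9,11,13\}$, and let $F:\CC^r\to\CC$, $r=(s+3)/2$, be the
polynomial \eqref{eq.brieskorn} which defines $B^s$. We obtain the
polynomial of $B^{s+8m}$ by adding the squares of $4m$ new variables. Write
these variables as $x+iy$ with $x,y\in\RR^{4m}=\HH^m$. Then $B^{s+8m}$
becomes the set $\Sigma_m$ of points $(w,x,y)\in\CC^r\times\HH^m\times\HH^m$
such that
\begin{equation*}
    F(w)+|x|^2-|y|^2+2i\langle x,y\rangle_{\RR}=0,\qquad
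    |w|^2+|x|^2+|y|^2=1 .
\end{equation*}
We shall compare it with the unit sphere $S_m$ of
$\RR^{s+1}\times\HH^m\times\HH^m$, which has the same dimension.

The group $\Sp(m)$ acts isometrically on $\Sigma_m$ and on $S_m$, by acting
on $x$ and $y$. The {\em span} of a point is the quaternionic subspace of
$\HH^m$ generated by $x$ and $y$, and its {\em rank} is the dimension of its
span. The rank is $0$, $1$ or $2$. For $j\leq m$, the inclusion
$\HH^j\subset\HH^m$ identifies $\Sigma_j$ and $S_j$ with the fixed sets of
$\Sp(m-j)$.

Let $j\leq 2$ and let $\Sigma_j^*$ be the set of points of rank $j$ in
$\Sigma_j$. The group $\Sp(j)$ acts freely on $\Sigma_j^*$, and the points of
rank $j$ in $\Sigma_m$ form the submanifold
\begin{equation}\label{eq.stratum}
    \Sp(m)\times_{\Sp(j)\times\Sp(m-j)}\Sigma_j^* .
\end{equation}
In particular $\Sigma_j\setminus\Sigma_j^*$ is a union of submanifolds of
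codimension at least four in $\Sigma_j$. Indeed $\Sigma_0$ has codimension
$8$ in $\Sigma_1$, and the points of rank one in $\Sigma_2$ form a bundle
over $\HH P^1$ with fibre $\Sigma_1^*$, which has codimension $4$.

\subsection{An equivariant homeomorphism}

\begin{proposition}\label{prop.h4}
There is an $\Sp(4)$-equivariant bi-Lipschitz homeomorphism
$h:S_4\to\Sigma_4$ which is a smooth embedding on an invariant hemisphere.
\end{proposition}

\begin{proof}
Let $G=\Sp(4)$. The tangent representation of $\Sigma_4$ at any point of
$\Sigma_0$ is $T=\RR^s\oplus\HH^4\oplus\HH^4$. Choose two points of
$\Sigma_0$ and small invariant closed balls $D_+$, $D_-$ around them, each
equivariantly diffeomorphic to the unit ball of $T$. Let $C$ be the
complement of their interiors. For $j=0,1,2$, the manifold $\Sigma_j$ is a
homotopy sphere, so $C_j=C\cap\Sigma_j$ is a simply connected $h$-cobordism.

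We claim that $C$ is equivariantly diffeomorphic to
$\partial D_+\times[0,1]$. We argue by induction on the rank, as in the
isovariant $h$-cobordism theorem of \cite{BQ}. Suppose that the points of
rank less than $j$ have a closed invariant neighborhood $P$ in $C$ which is
a union of tubular neighborhoods of the strata and has an invariant product
structure. For $j=0$ we take $P=\emptyset$. Let $E$ be the closure of
$C_j\setminus P$. It is a cobordism between manifolds with boundary
$\partial_+E$ and $\partial_-E$, and its side boundary is a product.

Since $P\cap C_j$ is a product, excision gives
\begin{equation*}
    H_*(E,\partial_\pm E)\simeq H_*(C_j,\partial_\pm C_j)=0 .
\end{equation*}
Up to homotopy, $E$ and $\partial_\pm E$ are obtained from $C_j$ and
$\partial_\pm C_j$ by removing closed unions of submanifolds of codimension
at least four. So they are simply connected, and $E$ is an $h$-cobordism.
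The connected group $\Sp(j)$ acts freely on $E$. By the homotopy exact
sequences of the quotient maps, $E/\Sp(j)$ is again a simply connected
$h$-cobordism. Its dimension is $s$, $s+5$ or $s+6$, hence at least $7$.
After rounding corners, the $h$-cobordism theorem for manifolds with
boundary \cite{Sma} extends the product structure from the side boundary to
$E/\Sp(j)$.

By \eqref{eq.stratum}, the points of rank $j$ in the closure of
$C\setminus P$ form a bundle over $E/\Sp(j)$ whose fibres are the
$G$-orbits. Using invariant connections which extend those already given on
the side boundary, we lift the product structure to this bundle and then to
its normal bundle. We get an invariant tubular neighborhood which is a
product, and we add it to $P$. After the step $j=2$ we have $P=C$. This
proves the claim.

Therefore $D_+\cup C$ is equivariantly diffeomorphic to the unit ball of
$T$, and so to the upper hemisphere of $S_4$. Let $h$ be such a
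diffeomorphism on the upper hemisphere. It maps the equator
diffeomorphically onto $\partial D_-$, and we extend it radially to a map
from the lower hemisphere to $D_-$. The radial extension of a
diffeomorphism of spheres is bi-Lipschitz, and it is equivariant here.
\end{proof}

\subsection{Extension to all dimensions}
The Riemannian distance on a compact smooth submanifold of a Euclidean space
is equivalent to the Euclidean one. So there is a constant $L_s$ such that
\begin{equation}\label{eq.chord}
    L_s^{-1}|p-p'|\leq|h(p)-h(p')|\leq L_s|p-p'|
    \qquad\text{for all } p,p'\in S_4 .
\end{equation}

\begin{proposition}\label{prop.hm}
For every $m\geq0$ there is a homeomorphism $h_m:S_m\to\Sigma_m$ which is
$L_s$-bi-Lipschitz for the induced Riemannian metrics and is a smooth
embedding on some nonempty open set.
\end{proposition}

\begin{proof}
It is enough to prove \eqref{eq.chord} for $h_m$, since the lengths of curves
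are then distorted by a factor at most $L_s$. For $m\leq4$ we restrict $h$ to
the fixed sets of $\Sp(4-m)$. Let $m>4$.

For $p\in S_4$, the point $h(p)$ has the same stabilizer in $\Sp(4)$ as $p$.
The span of a point is the fixed subspace of its stabilizer, so $p$ and
$h(p)$ have the same span. Every point of $S_m$ can be written $\gamma p$
with $\gamma\in\Sp(m)$ and $p\in S_4$, and we set
\begin{equation*}
    h_m(\gamma p):=\gamma h(p).
\end{equation*}
To see that this is well defined, suppose that $p$ and $\gamma p$ both lie in
$S_4$. There is $\gamma'\in\Sp(4)$ which agrees with $\gamma$ on the span of
$p$. Then $\gamma h(p)=\gamma'h(p)=h(\gamma'p)=h(\gamma p)$, as required. The
same construction applied to $h^{-1}$ gives the inverse of $h_m$.

The spans of two points of $S_m$ generate a subspace of dimension at most
four. So a single element of $\Sp(m)$ moves both points into $S_4$. Since
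$h_m$ is equivariant and the actions are isometric, $h_m$ satisfies
\eqref{eq.chord}.

Finally, let $p\in S_2$ be a point of rank two in the open hemisphere on
which $h$ is smooth. A local section of the bundle
$\Sp(m)\to\mathrm{Gr}_2(\HH^m)$ gives, for $p'$ near $p$ in $S_m$, an element
$\gamma(p')$ which depends smoothly on $p'$ and satisfies $\gamma(p)=1$ and
$\gamma(p')^{-1}p'\in S_2$. The formula
$h_m(p')=\gamma(p')h(\gamma(p')^{-1}p')$ shows that $h_m$ is smooth near $p$.
In the same way $h_m^{-1}$ is smooth near $h(p)$.
\end{proof}

\section{Bounds for homotopy spheres\label{sec.bounds}}

\subsection{Boundaries of parallelizable manifolds}
We pass from a generator to its multiples by using the conformal group of the
round metric $g_0$ of $S^n$.

\begin{proposition}\label{prop.sum}
Let $\Sigma$ be an oriented Riemannian homotopy sphere and let
$h:(S^n,g_0)\to\Sigma$ be an $L$-bi-Lipschitz homeomorphism which is a smooth
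embedding on a nonempty open set $O$. Then, for every $k\geq1$, the connected
sum of $k$ copies of $\Sigma$ has a smooth metric which is $2L$-bi-Lipschitz
to $(S^n,g_0)$.
\end{proposition}

\begin{proof}
We may assume that $h$ preserves the orientation, and we use it to regard
$\Sigma$ as $S^n$ with a second smooth structure. The two structures are
Lipschitz equivalent and agree on $O$. The metric $g$ of $\Sigma$ satisfies
\begin{equation}\label{eq.ae}
    L^{-2}g_0\leq g\leq L^2g_0\quad\text{almost everywhere}.
\end{equation}
Let $D\subset O$ be a closed round ball, and let $\chi$ be a smooth cut-off
function supported in $O$ and equal to $1$ near $D$. We replace $g$ by
$(1-\chi)g+\chi g_0$. Then \eqref{eq.ae} still holds, and $g=g_0$ near $D$.

Choose orientation preserving M\"obius transformations $\psi_1,\dots,\psi_k$
such that the balls $E_i=\psi_i(S^n\setminus\operatorname{int}D)$ are
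disjoint. We give $S^n$ the smooth structure transported from $\Sigma$ by
$\psi_i$ near $E_i$, and the standard one elsewhere. The result is the
connected sum of $k$ copies of $\Sigma$. Write $(\psi_i)_*g_0=a_i^2g_0$, and
let $g'$ be equal to $a_i^{-2}(\psi_i)_*g$ near $E_i$ and to $g_0$ elsewhere.
This is a continuous metric for the new smooth structure, and it satisfies
\eqref{eq.ae}. Any smooth metric between $g'/4$ and $4g'$ has the required
property.
\end{proof}

\begin{theorem}\label{thm.bP}
There is an absolute constant $L$ such that, for every $n\geq5$, every
$\Sigma\in bP_{n+1}$ carries a smooth Riemannian metric for which it is
$L$-bi-Lipschitz homeomorphic to the round unit sphere $S^n$.
\end{theorem}

\begin{proof}
We may assume that $n$ is odd and at least $7$. Write $n=s+8m$ with
$s\in\{7,9,11,13\}$. The finite cyclic group $bP_{n+1}$ is generated by
$B^n=\Sigma_m$, so $\Sigma$ is a connected sum of copies of $\Sigma_m$. By
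Propositions \ref{prop.hm} and \ref{prop.sum}, we can take for $L$ twice the
largest of the four constants in \eqref{eq.chord}.
\end{proof}

\subsection{Periodic families}
Let $p\geq5$ be a prime and $e=2p^2-2$. The Smith--Toda spectrum $V(1)$ is the
cofibre of the Adams map of the mod $p$ Moore spectrum, so its $K$-theory
vanishes. It has cells in dimensions $0$, $1$, $2p-1$ and $2p$. L.~Smith
\cite{Smi} constructed a map $v:\Sigma^eV(1)\to V(1)$ such that the composites
\begin{equation*}
    \beta_t:S^{te}\longrightarrow\Sigma^{te}V(1)
    \overset{v^t}{\longrightarrow}V(1)\longrightarrow S^{2p},\qquad t\geq1,
\end{equation*}
have order $p$. The dimension $te-2p$ is even, so there is a unique homotopy
sphere $\Sigma_{p,t}$ of that dimension with the same image as $\beta_t$ in
the homotopy of $G/O$, and it is exotic \cite{KM}.

The idea of obtaining Hitchin spheres in all dimensions from a fixed one, by
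compositions and Toda brackets, is taken from work of D.~Crowley, T.~Schick and
W.~Steimle on the Gromoll filtration \cite{CS,CSS}.

\begin{theorem}\label{thm.periodic}\
\begin{enumerate}[\rm (i)]
\item There is an absolute constant $L'$ such that, for every $n\geq9$ with
$n\equiv1,2\bmod8$, some homotopy $n$-sphere $\Sigma$ satisfies
$\alpha(\Sigma)\neq0$ and $\lambda(\Sigma,S^n)\leq L'$.
\item For every prime $p\geq5$ we have
$\sup_{t\geq1}\lambda(\Sigma_{p,t},S^{te-2p})<+\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
In both cases we may ignore finitely many dimensions, by Corollary
\ref{cor.dimension}. (Homotopy spheres with $\alpha\neq0$ exist in dimensions
$9$ and $10$ \cite{Hi}.) By Theorem \ref{thm.finite}, it is then enough to
factor the classes of the required spheres through one map $y:Y\to\PL/O$ with
$Y$ finite.

(i) Adams \cite{Ad} constructed an element of order two in $\pi_{17}^s$ with
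nonzero $KO$-degree. The surjection $\Theta_{17}\to\pi_{17}^s/\operatorname{im}J$
splits \cite{Bru}. Hence $\pi_{17}(\PL/O)$ has an element of order two with
$\alpha\neq0$. We extend it to a map
\begin{equation*}
    y:Y=S^{17}\cup_2e^{18}=\Sigma^{16}\RR P^2\longrightarrow\PL/O .
\end{equation*}
For every $j\geq0$ the group $\rKO(\Sigma^{8j}Y)\simeq\rKO(\RR P^2)$ is cyclic
of order four. Its generators are the elements whose restriction to the bottom
cell is not zero. By \eqref{eq.alpha}, $\kappa(y)$ is a generator of
$\rKO(Y)$.

There is a stable map $A:\Sigma^8Y\to Y$ which induces an isomorphism in
complex $K$-theory \cite{Ad}, and hence in real $K$-theory. It is a map of
spaces by Freudenthal's theorem, because $Y$ is $16$-connected and $\Sigma^8Y$
has dimension $26$. Composing its suspensions, we get $KO$-equivalences
$A_j:\Sigma^{8j}Y\to Y$. Thus $A_j^*\kappa(y)$ is a generator. If
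$g_j:S^{17+8j}\to Y$ is the restriction of $A_j$ to the bottom cell, it follows
that $\kappa(y\circ g_j)\neq0$. The Hopf map $\eta$ induces an isomorphism
$\rKO(S^{17+8j})\to\rKO(S^{18+8j})$, so $\kappa(y\circ g_j\circ\eta)\neq0$ as
well. By \eqref{eq.alpha}, the homotopy spheres $y\circ g_j$ and
$y\circ g_j\circ\eta$ have nonzero $\alpha$-invariant.

(ii) For $t_0$ large, the spectrum $\Sigma^{t_0e-2p}V(1)$ is the suspension
spectrum of a simply connected finite complex $Y$, and $v$ is induced by a map
$\Sigma^eY\to Y$. The composite of $v^{t_0}$ with the projection to the top
cell is a stable map $Y\to S^0$. It corresponds to a map
$b:Y\to Q_0S^0\simeq SG$.

The reduced homology of $Y$ is a finite $p$-group, and $G/\PL$ is equivalent to
$BO$ after localization at $p$, by Sullivan's theorem \cite[Chapter 4]{MM}.
Therefore $[Y,G/\PL]\simeq\rKO(Y)_{(p)}=0$, and $b$ lifts to $\PL$. Let
$y:Y\to\PL/O$ be induced by a lift. Let $g_j:S^{(t_0+j)e-2p}\to Y$ be the
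restriction to the bottom cell of the $j$-th iterate of $v$. Then $b\circ g_j$
represents $\beta_{t_0+j}$, so $y\circ g_j$ is the class of $\Sigma_{p,t_0+j}$,
up to orientation.
\end{proof}

\subsection{Scope of the bounds}

\begin{remarks}
1) Theorem \ref{thm.bP} gives $\lambda(M,M\#\Sigma)\leq L$ for every closed
connected oriented $n$-manifold $M$ and every $\Sigma\in bP_{n+1}$. Indeed,
choose a metric on $M$ which is round on a small ball, and in the proof of
Proposition \ref{prop.sum} place the $E_i$ inside this ball.

\smallskip\noindent 2) Theorem \ref{thm.bP} is not a special case of Theorem
\ref{thm.finite}. The group $[Y,\PL/O]$ is finite, and the order of $y$ in this
group annihilates all the classes $y\circ g$. So a fixed finite complex only
produces homotopy spheres of bounded order, whereas the generators of $bP_{4k}$
have unbounded order.

\smallskip\noindent 3) In Theorem \ref{thm.periodic} the metric on $S^n$ is the
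one given by Proposition \ref{prop.metrics}. We do not claim that it is round.
\end{remarks}

The general problem stated in the introduction remains open in the cokernel of
$J$. We have not proved that the bound of Theorem \ref{thm.periodic}\,(ii) can
be chosen independent of $p$, and we have no uniform bound for classes which
belong to neither of the two kinds of families considered here. By Theorem
\ref{thm.finite}, a positive answer for all homotopy spheres would follow if
the constants $L(y)$ attached to the skeleta of $\PL/O$ could be chosen
bounded.

\begin{thebibliography}{99}

\bibitem{Ad} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology \textbf{5}
(1966), 21--71.

\bibitem{Br} E. Brieskorn, \emph{Beispiele zur Differentialtopologie von
Singularit\"aten}, Invent. Math. \textbf{2} (1966), 1--14.

\bibitem{BQ} W. Browder and F. Quinn, \emph{A surgery theory for $G$-manifolds
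and stratified sets}, Manifolds--Tokyo 1973, Univ. Tokyo Press, 1975, 27--36.

\bibitem{Bru} G. Brumfiel, \emph{On the homotopy groups of BPL and PL/O. II},
Topology \textbf{8} (1969), 305--311.

\bibitem{CWY} S. Cappell, S. Weinberger and M. Yan, \emph{Topological
classification of multiaxial $U(n)$-actions}, arXiv:1108.2336.

\bibitem{Ca} S. Cattalani, \emph{Quantitative smoothing of polyhedral
manifolds}, arXiv:2412.00384.

\bibitem{CS} D. Crowley and T. Schick, \emph{The Gromoll filtration,
$KO$-characteristic classes and metrics of positive scalar curvature}, Geom.
Topol. \textbf{17} (2013), 1773--1789.

\bibitem{CSS} D. Crowley, T. Schick and W. Steimle, \emph{The Gromoll
filtration, Toda brackets and positive scalar curvature}, J. Topol. \textbf{11}
(2018), 1077--1111.

\bibitem{DH} M. Davis and W.-C. Hsiang, \emph{Concordance classes of regular
$U_n$ and $Sp_n$ actions on homotopy spheres}, Ann. of Math. \textbf{105}
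(1977), 325--341.

\bibitem{HM} M.~W. Hirsch and B. Mazur, \emph{Smoothings of piecewise linear
manifolds}, Ann. of Math. Studies 80, Princeton Univ. Press, 1974.

\bibitem{Hi} N. Hitchin, \emph{Harmonic spinors}, Adv. Math. \textbf{14}
(1974), 1--55.

\bibitem{Ka} H. Karcher, \emph{On Shikata's distance between differentiable
structures}, Manuscripta Math. \textbf{6} (1972), 53--69.

\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres. I},
Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem{KS} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on
topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies
88, Princeton Univ. Press, 1977.

\bibitem{KT} K. Kondo and M. Tanaka, \emph{Approximations of Lipschitz maps via
immersions and differentiable exotic sphere theorems}, arXiv:1408.6036.

\bibitem{MM} I. Madsen and R.~J. Milgram, \emph{The classifying spaces for
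surgery and cobordism of manifolds}, Ann. of Math. Studies 92, Princeton Univ.
Press, 1979.

\bibitem{MW} F. Manin and S. Weinberger, \emph{Quantitative PL bordism},
arXiv:2311.16389.

\bibitem{Sh} Y. Shikata, \emph{On a distance function on the set of
differentiable structures}, Osaka J. Math. \textbf{3} (1966), 65--79.

\bibitem{Sma} S. Smale, \emph{On the structure of manifolds}, Amer. J. Math.
\textbf{84} (1962), 387--399.

\bibitem{Smi} L. Smith, \emph{On realizing complex bordism modules.
Applications to the stable homotopy of spheres}, Amer. J. Math. \textbf{92}
(1970), 793--856.

\bibitem{Su} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms},
Geometric topology (Athens, Ga., 1977), Academic Press, 1979, 543--555.

\bibitem{Wh} J.~H.~C. Whitehead, \emph{Manifolds with transverse fields in
Euclidean space}, Ann. of Math. \textbf{73} (1961), 154--212.

\end{thebibliography}

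\end{document}
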